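\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sd}{\mathsf d}
\newcommand{\sS}{\mathsf S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sg}{\mathsf g}
\newcommand{\sr}{\mathsf r}
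\newcommand{\bu}{\mathbf u}
\newcommand{\bV}{\mathbf V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\CK}{Cauchy--Kowalevski}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Vanishing Viscosity Limit to Analytic Fronts]{Vanishing Viscosity Limit to Analytic Shocks and Vortex Sheets for Compressible Navier--Stokes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that curved shocks, vortex sheets and entropy waves of the multidimensional compressible Euler equations are, for a short time, vanishing viscosity limits of smooth solutions of the Navier--Stokes--Fourier system. The flow is required to be analytic on each side near the fronts. The jumps may be arbitrarily large, and no stability hypothesis is made on the fronts or on their viscous profiles. We invert the viscous operator in a parameterisation chosen for that purpose, and run a \CK{} iteration on the resulting integral equations until the error is exponentially small.
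\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Navier--Stokes--Fourier system for the density, velocity and temperature $U=(\rho,u,\theta)$ of an ideal gas on $\TT^d=\R^d/\mathbb Z^d$, $d\ge2$, is
\begin{equation}\label{NS}
\begin{aligned}
\del_t\rho+\dv(\rho u)&=0,\\
\del_t(\rho u)+\dv(\rho u\otimes u)+\nabla p&=\nu\dv S(\nabla u),\\
\del_t(\rho e)+\dv((\rho e+p)u)&=\nu\dv\big(S(\nabla u)u+\kappa b(\theta)\nabla\theta\big).
\end{aligned}
\end{equation}
Here $p=\rho\theta$, $e=c_v\theta+|u|^2/2$, and
\[ S(M)=b(\theta)\big(\mu(M+M^{\mathsf T})+\lambda(\tr M)I\big). \]
The constants satisfy $c_v,\mu,\kappa>0$ and $\mu+\lambda\ge0$, and we put $c_p=c_v+1$. The function $b$ is positive and analytic on $(0,\infty)$, so constant coefficients and the power laws of kinetic theory are both allowed. Setting $\nu=0$ gives the compressible Euler equations. We are concerned with the following piecewise smooth solutions.

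\begin{defn}\label{def-flow}
A \emph{flow with analytic fronts} is a weak solution $U^E$ of the Euler equations on $[0,t_0]\times\TT^d$, with $\rho,\theta$ bounded below by a positive constant, which is $C^\infty$ outside finitely many disjoint, compact, connected, two-sided hypersurfaces $\Sigma_i(t)$. Each moving hypersurface, and the restrictions $U_\pm$ of $U^E$ to its two sides, must extend analytically to a neighbourhood of $\{0\}\times\Sigma_i(0)$ in $\R\times\TT^d$. Each front is of one of two types:
\begin{enumerate}
\item a \emph{shock}: at every point the fluid crosses from the side $-$ to the side $+$, and $\rho_+>\rho_-$;
\item a \emph{contact}: no fluid crosses the front, and hence $p_+=p_-$ on it.
\end{enumerate}
\end{defn}

At a contact, the tangential velocity may jump (a vortex sheet), and so may the density and temperature (an entropy wave). Flows of this kind are plentiful. Any analytic hypersurface that advances supersonically into an analytic flow is a shock for a suitable $U_+$, by the Rankine--Hugoniot relations and the classical \CK{} theorem. Harabetian \cite{Har} constructs both types of front from piecewise analytic initial data.

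It is an old problem to decide which discontinuous Euler flows are limits of solutions of \eqref{NS} as $\nu\to0$. In one dimension there is an extensive theory, for physical or artificial viscosity: see \cite{HL,GX,Rou,KV} for shocks, \cite{Ma} for contacts, and \cite{BB} for data of small variation. In several dimensions the main result is due to Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ}. They proved that a smooth curved shock is such a limit \emph{provided that} its viscous profiles satisfy a uniform Evans function condition, which expresses spectral stability. For strong shocks this condition is supported by computation \cite{HLZ}, but we know of no proof. The recent papers \cite{CCVW} and \cite{Wang} treat the limit to planar shocks in two and three dimensions.

Less is known for contacts. Vortex sheets are violently unstable in three dimensions, and also in two dimensions unless the jump is sufficiently supersonic (see \cite{CS}). The limit has been justified for circularly symmetric isentropic flow \cite{Lu}, where the symmetry excludes the instability. We are not aware of any result for a curved compressible vortex sheet without symmetry. Analyticity has been used against similar instabilities for boundary layers \cite{SC,WWZ} and for thin layers of inviscid incompressible fluid \cite{CLS,EFM}.

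In this paper, we solve the problem locally in time for every flow with analytic fronts. Put $\delta_i=\nu$ if $\Sigma_i$ is a shock, and $\delta_i=\sqrt\nu$ if it is a contact.

\begin{thm}\label{main-thm}
Let $U^E$ be a flow with analytic fronts. Then there are $T_*,\nu_0,C>0$ such that for every $0<\nu\le\nu_0$, the system \eqref{NS} has a solution $U^\nu\in C^\infty([0,T_*]\times\TT^d)$ with $\rho^\nu,\theta^\nu\ge1/C$ and
\begin{equation}\label{main-est}
|U^\nu(t,x)-U^E(t,x)|\le C\sum_i\Big(1+\frac{\dist(x,\Sigma_i(t))}{\delta_i}\Big)^{-3/4}.
\end{equation}
In particular, $\|U^\nu-U^E\|_{L^\infty(0,T_*;L^2)}$ is $O(\nu^{1/4})$, and it is $O(\nu^{1/2})$ if all the fronts are shocks.
\end{thm}

There is no condition on the size of the jumps, the Mach number, or the shape of the fronts. As in \cite{GX} and \cite{GMWZ}, the initial data $U^\nu(0)$ are part of the construction and contain the viscous layers. We make no claim about other initial data, about non-analytic fronts, or about the whole lifespan of $U^E$.

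The method comes from the work of Khor and Rodrigo \cite{KR} on sharp fronts for singular SQG. Their equation has order greater than one. They use the freedom of parameterisation to give the top order operator constant coefficients, invert it, and apply an abstract \CK{} theorem to what is left. For us the operator in question is the viscosity across the layer. At a contact, we label the material surfaces so that it becomes a heat operator with constant coefficients. At a shock it becomes an ordinary differential operator. Unlike in \cite{KR}, the remainder still contains too many derivatives, but each extra derivative carries a factor of the layer thickness $\delta$. The iteration can therefore be run for $c/\delta$ steps, leaving an error $e^{-c/\delta}$. No instability of the layer grows faster than $e^{Ct/\delta}$, so this is enough for $t<c/C$. Stopping an analytic iteration in this way goes back to Neishtadt \cite{Nei}, and Lebeau \cite{Leb} used exponentially accurate approximations against exponential growth in nonlinear optics.

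The paper proceeds as follows. In Section \ref{sec-prelim}, we fix coordinates and recall the viscous shock profile. In Section \ref{sec-rewrite}, we rewrite \eqref{NS} near each type of front. In Section \ref{sec-CK}, we prove a truncated \CK{} theorem and use it to solve these equations up to an exponentially small error. In Section \ref{sec-exact}, we pass to exact solutions and prove Theorem \ref{main-thm}.

\section{Preliminaries}\label{sec-prelim}

Until Section \ref{sec-exact} we work near one front and drop the index $i$. Let $\Gamma=\Sigma(0)$, and write $\Sigma(t)=\gamma(t,\Gamma)$ with $\gamma$ analytic. Let $n=(n_1,\dots,n_d)$ be the unit normal pointing to the side $+$, and let $n_0=-\del_t\gamma\cdot n$. We use the coordinates $(t,\alpha,y)$ given by
\begin{equation}\label{coords}
x=\gamma(t,\alpha)+y\,n(t,\alpha),\qquad \alpha\in\Gamma.
\end{equation}
Vectors are always written in Cartesian components. Let $Z=(Z_1,\dots,Z_d)$ be the vector fields on $\Gamma$ obtained by projecting the coordinate vectors. They are analytic and span the tangent space. With $x_0=t$, we have
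\begin{equation}\label{derivs}
\del_{x_j}=n_j\del_y+\cT_j\quad(0\le j\le d),\qquad \sum_{j=1}^dn_j\cT_j=0,
\end{equation}
where $\cT_0-\del_t$ and $\cT=(\cT_1,\dots,\cT_d)$ are combinations of the $Z_i$ with coefficients analytic in $(t,\alpha,y)$. The symbol $\del$ will stand for any of $\del_t,Z_1,\dots,Z_d$. We also set
\[ z=y/\delta,\qquad \del_*=\delta\del_y,\qquad \cI f(t,\alpha,y)=\int_0^yf(t,\alpha,y')\,dy'. \]

Fix a smooth $\chi_+:\R\to[0,1]$ equal to $0$ for $z\le-1$ and to $1$ for $z\ge1$, and let $\chi_-=1-\chi_+$. Two analytic functions $f_\pm(t,\alpha,y)$ are joined across the layer by
\[ f^\sharp=\chi_-(z)f_-+\chi_+(z)f_+. \]
If $f_+=f_-$ at $y=0$, then
\begin{equation}\label{sharp}
\del_y(f^\sharp)=(\del_yf)^\sharp+z\chi_+'(z)\,\frac{f_+-f_-}{y},
\end{equation}
and the last quotient is analytic. We also fix $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$, and write $\psi_L=\psi(\cdot/L)$. Regularity in $z$ is measured by the local H\"older norm
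\[ |f|_k(z)=\|f(z+\cdot)\|_{C^{k,1/2}[-1,1]}. \]

The only fact that we need about viscous shocks is the following.

\begin{thm}[Gilbarg \cite{Gil}]\label{thm-Gil}
Let $U_\pm$ be constant states joined by a planar shock $\{n_0t+n\cdot x=0\}$ of any strength. Then \eqref{NS} with $\nu=1$ has a travelling wave $\bar U(n_0t+n\cdot x)$ with $\bar U(\pm\infty)=U_\pm$, unique up to translation. Its tangential velocity is constant, and $\bar u\cdot n$ has strictly negative derivative. For the planar system of ordinary differential equations satisfied by $(\bar u\cdot n,\bar\theta)$, the state $U_-$ is a nondegenerate unstable node and $U_+$ is a saddle.
\end{thm}

\section{Rewriting the equations near a front}\label{sec-rewrite}

\subsection{Equations at a shock}
Here $\delta=\nu$. Put $W=(u,\theta)$, and write \eqref{NS} as $\sum_{j=0}^d\del_{x_j}F_j=0$, where the $F_j$ are analytic functions of $U$ and $\nu\nabla W$. We take as unknowns $W$ and the normal flux $G=\sum_{j=0}^dn_jF_j$. The first component of $G$ is $\rho(n_0+u\cdot n)$, and this determines $\rho$ because $n_0+u\cdot n>0$. The other components are affine in $\del_*W$. The matrix of coefficients is block triangular, with diagonal blocks $-b(\mu I+(\mu+\lambda)n\otimes n)$ and $-\kappa b$, so it is invertible. Since the $n_j$ do not depend on $y$, \eqref{NS} is equivalent to
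\begin{align}
\del_yG&=-\sum_{j=0}^d\cT_jF_j,\label{shock-G}\\
\del_*W&=\Phi(t,\alpha,G,W)+\Psi(t,\alpha,y,W)\,\delta ZW,\label{shock-W}
\end{align}
with $\Phi,\Psi$ analytic. The Euler states $(G_\pm,W_\pm)$ satisfy \eqref{shock-G} with $\nu=0$, and $\Phi(t,\alpha,G_\pm,W_\pm)=0$. The Rankine--Hugoniot relations say that $G_+=G_-$ at $y=0$. We will integrate \eqref{shock-G} outwards from this value, as in the inverse method for detached shocks \cite{GL}.

Let $G^0(\alpha)$ and $W^0_\pm(\alpha)$ be the values at $t=y=0$. The profile $\bar W(\alpha,z)$ of Theorem \ref{thm-Gil} solves $\del_z\bar W=\Phi(0,\alpha,G^0,\bar W)$. We fix the translation by requiring $\bar u\cdot n$ to equal the mean of its two limits at $z=0$, and we write
\[ \bar W=\chi_-W_-^0+\chi_+W_+^0+\tilde W,\qquad A=\del_W\Phi(0,\alpha,G^0,\bar W),\qquad A_\pm=A|_{z=\pm\infty}. \]
Let $C^k_\beta$ be the space of functions on $\R$ with $\sup(1+|z|)^\beta|f|_k<\infty$.

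\begin{lem}[Analyticity of the profile]\label{lem-profile}
Let $k\ge1$ and $\beta>0$. The operator $\del_z-A:C^k_\beta\to C^{k-1}_\beta$ has a bounded right inverse $\mathcal G$, the same for all $k$ and $\beta$. Both $\mathcal G$ and $\tilde W\in C^k_\beta$ depend analytically on $\alpha\in\Gamma$.
\end{lem}

\begin{proof}
The linearised equation for the tangential velocity is $\mu b\,\del_zf=G^0_1f$, where $G_1^0>0$ is the mass flux. Together with Theorem \ref{thm-Gil}, this shows that all eigenvalues of $A_-$ are positive, while $A_+$ has one negative eigenvalue and the others are positive. Thus $\del_z-A$ has an exponential dichotomy on each half-line.

Given a right-hand side in $C^{k-1}_\beta$, the solutions on $[0,\infty)$ with the required decay form a one-parameter family. Each of them continues to a solution in $C^k_\beta$ on $\R$, because the homogeneous flow contracts exponentially as $z$ decreases to $-\infty$. So the operator is onto, and its kernel is spanned by $\del_z\bar W$. Since $\del_z\bar u\cdot n\ne0$, it becomes an isomorphism when we also prescribe the component $u\cdot n$ at $z=0$. Prescribing the value $0$ defines $\mathcal G$. The analytic implicit function theorem and the uniqueness in Theorem \ref{thm-Gil} give the analyticity of $\tilde W$, and hence that of $\mathcal G$.
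\end{proof}

\subsection{Equations at a contact}
Here $\delta=\sqrt\nu$. Transport across the layer would cost a derivative in $y$ that we cannot afford, so we use material surfaces as coordinate surfaces. This is a form of the von Mises transformation; a material foliation is also used in \cite{EFM}. We replace $y$ in \eqref{coords} by an unknown $Y(t,\alpha,y)$ with $Y(t,\alpha,0)=0$, so that $y$ is now a label. With $h=\del_yY$, \eqref{derivs} becomes
\[ \del_{x_j}=h^{-1}N_j\del_y+\cT_j,\qquad N_j=n_j-\cT_jY, \]
where the coefficients of $\cT_j$ are evaluated at $Y$. We write $\cT_j'$ for the operator whose coefficients are the $Y$-derivatives of these. The vector $N=(N_1,\dots,N_d)$ satisfies $n\cdot N=1$. Define two projections onto $n^\perp$ by
\[ \Pi f=f-(n\cdot f)n,\qquad \Pi'f=f-(n\cdot f)N. \]

The unknowns are four scalars $\sigma,\eta,P,q$ and a vector $v\in\R^d$. From them we define, in this order,
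\begin{equation}\label{defs}
\begin{gathered}
\theta=\exp(\eta)P^{1/c_p},\quad p=P(1+\delta q),\quad \rho=p/\theta,\quad h=\sigma/\rho,\quad Y=\cI h,\\
\omega=-\frac{N_0+N\cdot\Pi v}{N\cdot N},\qquad u=\Pi v+\omega N.
\end{gathered}
\end{equation}
Then $N_0+u\cdot N=0$, so the material derivative is $D=\cT_0+u\cdot\cT$, which does not contain $\del_y$. We abbreviate
\[ \nabla_*=\delta\nabla=h^{-1}N\del_*+\delta\cT,\qquad \sS=S(\nabla_*u),\qquad \sH=\kappa b(\theta)\nabla_*\theta. \]

\begin{prop}[Equations in material coordinates]\label{prop-contact}
Suppose that $\sigma,P,p>0$. The functions \eqref{defs} solve \eqref{NS} if
\begin{align}
D\sigma&=-\sigma\big(\cT\cdot u+\cT_0'Y+u\cdot\cT'Y\big),\label{c-sigma}\\
\Pi Dv&=-\Pi'\big((D\Pi)v+\omega DN+\theta\,\cT\log p\big)+\rho^{-1}\Pi'(\nabla_*\cdot\sS),\label{c-v}\\
c_p\,p\,D\eta&=\nabla_*\cdot\sH+\sS:\nabla_*u+P\,\delta Dq,\label{c-eta}\\
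\del_yP&=-\sigma\,n\cdot Du-n\cdot\sS\,\del_*N+h\,n\cdot(\delta\cT\cdot\sS),\label{c-P}\\
q&=P^{-1}\,n\cdot\sS N.\label{c-q}
\end{align}
\end{prop}

\begin{proof}
The system \eqref{NS} is equivalent to
\begin{gather*}
D\rho+\rho\dv u=0,\qquad \rho Du+\nabla p=\nabla_*\cdot\sS,\\
c_p\rho D\theta-Dp=\nabla_*\cdot\sH+\sS:\nabla_*u.
\end{gather*}
Differentiating $N_0+u\cdot N=0$ in $y$ gives $N\cdot\del_yu=Dh+h(\cT_0'Y+u\cdot\cT'Y)$. Since $\dv u=h^{-1}N\cdot\del_yu+\cT\cdot u$, the first equation is \eqref{c-sigma}.

As $\Pi'N=0$ and $\Pi'\Pi=\Pi$, applying $\rho^{-1}\Pi'$ to the second equation gives \eqref{c-v}. Its scalar product with $hn$ is
\[ \sigma\,n\cdot Du+\del_yP+\del_*(Pq)=n\cdot(\del_*\sS)N+h\,n\cdot(\delta\cT\cdot\sS), \]
which follows from \eqref{c-P} and \eqref{c-q}. Finally, $c_p\rho D\theta-Dp=c_p\,p\,D\eta-P\delta Dq$, so the third equation is \eqref{c-eta}.
\end{proof}

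The component $n\cdot v$ does not enter \eqref{defs}. We complete the system by imposing
\begin{equation}\label{c-nv}
\del_t(n\cdot v)=\mu\,\del_*^2(n\cdot v).
\end{equation}

\subsection{Structure of the contact equations}\label{subsec-structure}
Let $\bV=(\sigma,v,\eta)$ and $\bu=(\bV,P,Y,\del_tY,ZY)$. The quantities $u,\theta,N,\omega$ are analytic functions of $(t,\alpha,\bu)$. Equations \eqref{c-sigma}--\eqref{c-eta} and \eqref{c-nv} take the form
\begin{equation}\label{structure}
\del_t\sigma=E_\sigma,\qquad \del_tv=E_v+K_v+\del_*J_v,\qquad \del_t\eta=E_\eta+K_\eta+\del_*J_\eta,
\end{equation}
with the following dependencies.
\begin{enumerate}
\item The inviscid terms $E=(E_\sigma,E_v,E_\eta)$ are analytic in $(t,\alpha,\bu)$ and affine in $Z\bu$.
\item Each $K$ is a finite sum of products of an analytic function of $(t,\alpha,\bu,\delta q)$ with one or more of the factors
\[ \del_*\bu,\quad\delta,\quad\delta Z\bu,\quad\delta Zh,\quad\delta Z\sS,\quad\delta Z\sH,\quad\delta\del q. \]
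\item The fluxes are
\begin{equation}\label{fluxes}
\begin{gathered}
J_v=\mu(\sg\Pi+n\otimes n)\del_*v+J_v',\qquad J_\eta=\frac{\kappa}{c_p}\,\sg\,\del_*\eta+J_\eta',\\
\sg=\frac{b(\theta)P\,N\cdot N}{\sigma^2\theta}.
\end{gathered}
\end{equation}
Each $J'$ has the form described in (2), and each of its terms contains $\del_*P$, or $\delta q$, or one of the factors in (2) other than $\del_*\bu$.
\end{enumerate}
For (1), the only time derivative to examine is $\del_tN$ in \eqref{c-v}, and this involves only $\bu$ and $Z\del_tY$. For (2) and (3), we write
\[ \rho^{-1}\Pi'(\nabla_*\cdot\sS)=\sigma^{-1}\Pi'(\del_*\sS)N+\rho^{-1}\Pi'(\delta\cT\cdot\sS), \]
which equals $\del_*(\sigma^{-1}\Pi'\sS N)$ up to terms of type $K$. Up to terms containing $\delta Zu$,
\[ \sigma^{-1}\Pi'\sS N=\mu\,\sg\,(1+\delta q)(\Pi\del_*v+\omega\del_*N),\qquad\text{where }\del_*N=-\delta\cT h-\delta h\cT'Y. \]
In the same way $p^{-1}\nabla_*\cdot\sH$ produces the flux $(\sigma\theta)^{-1}N\cdot\sH$, whose main part is $\kappa\sg(1+\delta q)(\del_*\eta+c_p^{-1}\del_*\log P)$.

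We are still free to choose the labels, and we do so to make $\sg$ close to $1$. On each side, transport by $u_\pm$ the function whose value at $t=0$ is $(\rho_\pm/b(\theta_\pm))^{1/2}$ times the signed distance to $\Gamma$. This gives an analytic label $y$ that vanishes on the front, and by inversion an analytic function $Y_\pm$. Define
\[ h_\pm=\del_yY_\pm,\quad \sigma_\pm=\rho_\pm h_\pm,\quad v_\pm=\Pi'u_\pm,\quad P_\pm=p_\pm,\quad \eta_\pm=\log(\theta_\pm p_\pm^{-1/c_p}). \]
By the calculation above without the viscous terms, the Euler equations read
\begin{equation}\label{euler-contact}
\del_t\bV_\pm=E(\bu_\pm),\qquad \del_yP_\pm=-\sigma_\pm\,n\cdot Du_\pm.
\end{equation}
Moreover $P_+=P_-$ at $y=0$, and $\sg_\pm=1$ at $t=y=0$. As a first approximation we take $v^\circ=v^\sharp$, $\eta^\circ=\eta^\sharp$, $P^\sharp$, $q=0$, and
\begin{equation}\label{sigma0}
\sigma^\circ=\Big(\Big(\frac{\sigma h}{b(\theta)}\Big)^{\!\sharp}\;\frac{b(\theta^\circ)P^\sharp}{\theta^\circ}\Big)^{1/2},\qquad \theta^\circ=\exp(\eta^\sharp)(P^\sharp)^{1/c_p}.
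\end{equation}
Then $\bV^\circ=\bV_\pm$ for $\pm z\ge1$. With this choice $\sg$ is close to $1$ throughout the layer, however large the jump in temperature.

\section{A truncated \CK{} Theorem}\label{sec-CK}

We begin with the abstract statement. Let $\cX_a$ and $\cY_a$, for $a_0\le a\le a_*$, be complex Banach spaces of functions on sets that shrink as $a$ increases, with restriction maps of norm at most one. Let $\cL$ be a linear differential operator.

\begin{thm}\label{thm-CK}
Suppose that there are $m,R,C_1>0$ such that the following hold for every $a\in[a_0,a_*-m]$.
\begin{enumerate}
\item[(CK1)] There is a linear map $\cS:\cY_a\to\cX_{a+m}$ of norm at most $C_1$, with
\[ \|f-\cL\cS f\|_{\cY_{a+m}}\le\tfrac14\|f\|_{\cY_a}. \]
\item[(CK2)] The map $\cN$ commutes with restriction, and is holomorphic from the ball of radius $2R$ in $\cX_a$ to the ball of radius $R/(4C_1)$ in $\cY_{a+m}$.
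\end{enumerate}
If $j\ge0$ is an integer with $a_0+(2j+1)m\le a_*$, then there is $w\in\cX_{a_*}$ such that
\[ \|w\|_{\cX_{a_*}}\le R,\qquad \|\cL w-\cN(w)\|_{\cY_{a_*}}\le2^{-j}R/(4C_1). \]
\end{thm}

\begin{proof}
By the Cauchy estimate, $\cN$ has Lipschitz constant at most $1/(4C_1)$ on the ball of radius $R$. Let $w_0=0$, $f_i=\cL w_i-\cN(w_i)$ and $w_{i+1}=w_i-\cS f_i$, and measure $f_i$ at $a=a_0+(2i+1)m$. Then
\[ f_{i+1}=(f_i-\cL\cS f_i)-\big(\cN(w_{i+1})-\cN(w_i)\big). \]
By induction, $\|f_i\|\le2^{-i}R/(4C_1)$ and $\|w_{i+1}\|\le C_1\sum_{l\le i}\|f_l\|\le R/2$.
\end{proof}

\subsection{The Banach scale}
Let $T>0$ be a small parameter, to be fixed at the end of this section. Assume that $\delta\le T^6$, and put
\[ \eps=\delta/T^2,\qquad \fm=\eps/T,\qquad \langle z\rangle=(1+z^2)^{1/2}. \]
We regard all functions as functions of $(\tau,\alpha,z)$, where
\begin{equation}\label{tau}
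t=T(\tau+\eps\langle z\rangle),\quad y=\delta z,\qquad\text{so that}\quad \del_t=T^{-1}\del_\tau,\quad \del_*=\del_z-\eps\langle z\rangle'\del_\tau.
\end{equation}
Integration in $y$ requires the time domain to shrink as $|y|$ grows. The variable $\tau$ lets us do this while starting the heat equation from one value of $\tau$ for all $z$.

Fix a complexification of $\Gamma$, and let $\ell(\alpha)$ be a constant multiple of the distance from $\alpha$ to $\Gamma$ in it. The constant is independent of $T$. We take it so large that $\{\ell\le3\}$ is compact, and all the analytic objects of Sections \ref{sec-prelim} and \ref{sec-rewrite} extend holomorphically to this set and stay close to their values at nearby real points.

\begin{defn}
For $\fm\le a\le1/10$, let $\cD_a$ be the set of complex $(\tau,\alpha,z)$ such that
\begin{gather*}
\sd_1:=1-a+\Re\tau-|\Im\tau|>0,\qquad \sd_2:=1-a-\Re\tau-\ell(\alpha)-3\eps|\Re z|>0,\\
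\text{and either }z\in\R\text{ or }10|\Im z|<|\Re z|-a/\eps.
\end{gather*}
Write $\sd=\min(\sd_1,\sd_2)$ and $\varpi=(1+|z|)^{-3/4}$. We consider functions defined at $(\tau,\alpha,z+z')$ for $(\tau,\alpha,z)\in\cD_a$ and $z'\in[-1,1]$, which are holomorphic in $(\tau,\alpha)$, and also in $z$ in the two sectors. For $k\ge2$, the spaces $B^k$ and $X^k$ are given by the norms
\begin{align*}
\|f\|_{B^k}&=\sup_{\cD_a}\big(|f|_k+\sd_2^{1/2}|Zf|_k+\sd^{1/2}|\del_\tau f|_{k-2}\big),\\
\|f\|_{X^k}&=\sup_{\cD_a}\varpi^{-1}\big(|f|_k+\sd_2^{1/2}|Zf|_k+\sd^{1/2}|\del_\tau f|_{k-2}\big).
\end{align*}
\end{defn}

Weighting by a fractional power of the distance to the boundary is the device of \cite{Caf}; a variant is used in \cite{KR}. On $\cD_a$ we have $|t|\le CT$ and $|y|\le T^2$. Non-real $z$ satisfy $|\Re z|>1/T$, and our cutoff functions are extended to them as constants. A real shift of $z$ by at most $1/(3T)$ maps $\cD_{a+\fm}$ into $\cD_a$ without decreasing $\sd_1$ or $\sd_2$.

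We suppress $a$ by means of the following convention. \emph{In each estimate, the right-hand side is measured on $\cD_a$, and the left-hand side on $\cD_{a+C\fm}$. All constants are independent of $a$, $T$ and $\delta$.} We fix a large integer $k$, on which the constants may depend. We write $f\sim_kf_\pm$ if $\|f-f^\sharp\|_{X^k}\le C$.

\begin{lem}[Products and Cauchy estimates]\label{lem-calc}
The following hold for every $k\ge2$, with $k\ge3$ where $X^{k-1}$ appears.
\begin{enumerate}
\item $B^k$ is a Banach algebra and $X^k$ is a module over it. Composition with a holomorphic function $F$ is locally bounded on $B^k$, and locally $\|F(f)-F(g)\|_{X^k}\le C\|f-g\|_{X^k}$.
\item We have $\|\del_zf\|_{X^{k-1}}\le C\|f\|_{X^k}$, and
\[ \|\eps\del_\tau f\|_{X^k}+\|\eps Zf\|_{X^k}\le CT\|f\|_{X^k},\qquad \|\eps f\|_{X^k}\le CT\|f\|_{B^k}. \]
\item Let $f\sim_kf_\pm$. Then $F(t,\alpha,y,f)\sim_kF(t,\alpha,y,f_\pm)$, provided that the arguments stay in a fixed compact subset of the domain of $F$. Also $\del_*f$ is bounded in $X^{k-1}$, while $\delta f$, $\delta\del f$ and $(\del_*-\del_z)f$ are $O(T)$ in $X^k$.
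\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the product and chain rules. For (2), apply the Cauchy estimate on discs of radius $c\fm$, in $\tau$ or along the complex flow of $Z_i$, to $f$, $Zf$ and $\del_\tau f$, and recall that $\eps/\fm=T$. The last inequality holds because $\eps\varpi^{-1}\le C\eps^{1/4}\le CT$. The first claim in (3) follows from (1), since $f^\sharp=f_\pm$ for $\pm z\ge1$ and the weight is irrelevant for bounded $z$. The others follow from (2) applied to $f-f^\sharp$ and a direct computation for $f^\sharp$.
\end{proof}

\subsection{Inverting the leading operators}
The first lemma says that integration across the front recovers a derivative along it.

\begin{lem}[Integration in $y$]\label{lem-I}
Let $F=f\,\del g$ or $F=fg$, where one of $f,g$ is bounded in $X^{k-1}$ and the other in $B^{k-1}$. Then $\|\cI F\|_{X^k}\le CT$.

Consequently, let $F$ be a finite sum of products $f\,\del g$ and $fg$ with $f\sim_{k-1}f_\pm$ and $g\sim_{k-1}g_\pm$, and let $F_\pm$ be the same expression in $f_\pm,g_\pm$. If $F_\pm=\del_yH_\pm$, with $H_\pm$ analytic and $H_+=H_-$ at $y=0$, then
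\begin{equation}\label{I-est}
\big\|H_\pm|_{y=0}+\cI F-H^\sharp\big\|_{X^k}\le CT.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{tau},
\[ \cI F(\tau,\alpha,z)=\delta\int_0^zF\big(\tau+\eps\langle z\rangle-\eps\langle\zeta\rangle,\alpha,\zeta\big)\,d\zeta. \]
We integrate along the real axis and then, if $z$ is not real, along a segment of slope at most $1/10$ in the sector. Parameterise the path by $\xi=\eps|\Re(z-\zeta)|\in[0,\xi_0]$. The increment $\eps\langle z\rangle-\eps\langle\zeta\rangle$ has real part $\xi+O(\eps)$, and imaginary part at most $\xi/10+O(\eps)$ in absolute value. The errors $O(\eps)$ are absorbed by the margin $\fm$. So the path stays in the domain of $F$, and along it $\sd_1$ and $\sd_2$ exceed their values at $(\tau,\alpha,z)$ by at least $\xi/2$.

The hypothesis and the Cauchy estimate give
\[ |F|+\sd_2|ZF|+\sd|\del_\tau F|\le CT^{-1}\varpi\,\sd^{-1/2}. \]
Also $\varpi(\zeta)\le C\varpi(z)(1-\xi/\xi_0)^{-3/4}$. The last factor is increasing in $\xi$ and has mean $4$, so it may be replaced by $4$ when integrated against a decreasing function. We have $\delta|d\zeta|\le CT^2d\xi$, and
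\begin{gather*}
\int_0^1\xi^{-1/2}d\xi\le C,\qquad \int_0^\infty(\sd_2+\xi)^{-1}\xi^{-1/2}d\xi\le C\sd_2^{-1/2},\\
\int_0^\infty(\sd+\xi)^{-3/2}d\xi\le C\sd^{-1/2}.
\end{gather*}
As $Z$ and $\del_\tau$ commute with $\cI$, this proves
\[ |\cI F|+\sd_2^{1/2}|Z\cI F|+\sd^{1/2}|\del_\tau\cI F|\le CT\varpi. \]
The derivatives and H\"older seminorms in $z$ are now estimated inductively from the identity
\[ \del_z\cI F=\delta F+\eps\langle z\rangle'\del_\tau\cI F. \]
Here $\|\delta F\|_{X^{k-1}}\le CT$, and $\eps\del_\tau$ is bounded by the Cauchy estimate, as in Lemma \ref{lem-calc}.

By \eqref{sharp}, the function in \eqref{I-est} equals $\cI\big(F-F^\sharp-z\chi_+'(H_+-H_-)/y\big)$. We write
\[ f\del g-(f\del g)^\sharp=(f-f^\sharp)\del g+f^\sharp\del(g-g^\sharp)+\big(f^\sharp\del g^\sharp-(f\del g)^\sharp\big), \]
and similarly for $fg$. The last bracket is smooth and supported in $|z|\le1$, so the first part applies to every term.
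\end{proof}

Next we invert the operator at a shock. Put $L=1/(20T)$ and
\[ \bar W_L=\chi_-W^0_-+\chi_+W_+^0+\psi_L\tilde W,\qquad A_L=\del_W\Phi(0,\alpha,G^0,\bar W_L). \]

\begin{lem}[The profile operator]\label{lem-ODE}
There is a linear map $\cS$ such that
\[ \|\cS f\|_{X^k}\le C\|f\|_{X^{k-1}},\qquad \|(\del_z-A_L)\cS f-f\|_{X^{k-1}}\le CT\|f\|_{X^{k-1}}. \]
\end{lem}

\begin{proof}
Let $g_\pm(\alpha,z)$ be the exponentially decaying fundamental solutions of $\del_z-A_\pm$. With $*$ denoting convolution in $\Re z$, set
\[ \cS f=\psi_L\,\mathcal G(\psi_{2L}f)+\sum_\pm\chi_\pm(1-\psi_L)\,\big((\psi_Lg_\pm)*f\big). \]
The value at $z$ depends only on the values of $f$ at $z+z'$ for real $|z'|\le6L$, and such shifts are allowed. In the sectors $\cS$ is a convolution, so it preserves holomorphy. It commutes with $\del_\tau$ and is holomorphic in $\alpha$. The first bound therefore follows from Lemma \ref{lem-profile} and the decay of $g_\pm$.

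For the second, note that $(\del_z-A_\pm)(\psi_Lg_\pm)$ is the Dirac mass plus $\psi_L'g_\pm$. Every error term thus contains one of $\psi_L'$, $\psi_L(A-A_L)$ or $\chi_\pm(1-\psi_L)(A_\pm-A_L)$. Each of these is $O(1/L)$, together with its derivatives.
\end{proof}

At a contact, the right-hand sides are of three kinds. We define
\begin{gather*}
[f]=\sup_{\cD_a}\varpi^{-1}\sd_2^{1/2}|f|_k,\\
\|f\|_{\mathrm{par}}=\inf\big\{T[f_1]+T^{1/2}\|f_2\|_{X^{k-1}}+\|f_3\|_{X^{k-1}}\;:\;f=f_1+f_2+\del_zf_3\big\}.
\end{gather*}

\begin{lem}[The heat operator]\label{lem-heat}
For each constant $\mu_*>0$ there is a linear map $\cS$ such that
\[ \|\cS f\|_{X^k}\le C\|f\|_{\mathrm{par}},\qquad \|(\del_t-\mu_*\del_z^2)\cS f-f\|_{\mathrm{par}}\le CT\|f\|_{\mathrm{par}}. \]
Also, $\del_t$ has a right inverse with $\|\cS f\|_{X^k}\le CT[f]$.
\end{lem}

\begin{proof}
Let $H(t,z)=\psi(z)(4\pi\mu_*t)^{-1/2}\exp(-z^2/4\mu_*t)$ for $|\arg t|\le\pi/4$ and $|t|\le3T$. If $\cD_{a'}$ is the smaller domain, let $\tau_*=a'-1$ be the vertex of its wedge $\{\sd_1>0\}$, and set
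\[ \cS f(\tau)=T\int_{\tau_*}^\tau H\big(T(\tau-\tau')\big)*f(\tau')\,d\tau'. \]
The integral is along a segment, on which $\sd_2(\tau')\ge\sd_2(\tau)+|\tau-\tau'|/2$. The operator $\cS$ preserves holomorphy and commutes with $Z$ and $\del_z$. The weight $\varpi$ changes by a bounded factor over the support of $H$.

Since $\|H\|_{L^1_z}\le C$ and $|Zf_1|_k\le C\varpi\,\sd_2^{-3/2}[f_1]$, integration in $\tau'$ gives
\[ |\cS f_1|_k+\sd_2^{1/2}|Z\cS f_1|_k\le CT\varpi[f_1]. \]
For $f_2$, the bound $\|\del_zH\|_{L_z^1}\le C|t|^{-1/2}$ gives the same estimate with $CT^{1/2}\varpi\|f_2\|_{X^{k-1}}$ on the right. For $\del_zf_3$ we use the usual Schauder argument. We have
\[ \|\del_z^jH(t)*g\|_{L^\infty}\le C|t|^{1/4-j/2}\|g\|_{C^{0,1/2}},\qquad j=2,3. \]
Apply this to $g=\del_z^{k-1}f_3$ and $g=\del_z^{k-1}Zf_3$. To compare two points $z,z'$, use $j=2$ for $|t|\le|z-z'|^2$ and $j=3$ otherwise. This gives the estimate with $C\varpi\|f_3\|_{X^{k-1}}$ on the right.

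The function $(\del_t-\mu_*\del_z^2)H$ is supported in $1\le|z|\le2$, and is $O(e^{-c/T})$ with all its derivatives. Hence $f'=(\del_t-\mu_*\del_z^2)\cS f-f$ satisfies $[f']\le C\|f\|_{\mathrm{par}}$, which is the second bound. Finally, the identity $\del_\tau\cS f=T(\mu_*\del_z^2\cS f+f+f')$ controls $\sd^{1/2}|\del_\tau\cS f|_{k-2}$. For $\del_t$ alone, we replace $H$ by the Dirac mass.
\end{proof}

\subsection{Estimates}
We now put each system in the form $\cL w=\cN(w)$. In both cases we will show that there is a small $R_1>0$, independent of $T$, such that
\begin{equation}\label{key}
\|\cN(w)\|_{\cY}\le C\big(T^{1/4}+\|w\|_{\cX}^2\big)\qquad\text{for }\|w\|_{\cX}\le R_1.
\end{equation}
The purpose of $R_1$ is to keep the arguments of all analytic functions in compact subsets of their domains. The map $\cN$ is holomorphic, because it is built from bounded multilinear maps and holomorphic substitutions.

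\subsubsection*{Shocks}
Write $G=G^\sharp+\dot G$ and $W=W^\circ+\dot W$, where $W^\circ=W^\sharp+\psi_L\tilde W$. For $w=(\dot G,\dot W)$ let
\[ \|w\|_{\cX}=T^{-1/2}\|\dot G\|_{X^k}+\|\dot W\|_{X^k},\qquad \cL w=\big(\dot G,(\del_z-A_L)\dot W\big). \]
The norm of $\cY$ is the same, with $X^{k-1}$ in the second component. Lemma \ref{lem-ODE} gives (CK1) for small $T$. The integral form of \eqref{shock-G} is
\[ \dot G=\cN_G:=G_\pm|_{y=0}-\cI\sum_j\cT_jF_j-G^\sharp. \]
By Lemma \ref{lem-calc}, $\nu\nabla W=n\,\del_*W+\delta\cT W$ is bounded in $X^{k-1}$. Hence $F_j\sim_{k-1}F_{j,\pm}$, where $F_{j,\pm}$ are the Euler fluxes, and \eqref{I-est} gives $T^{-1/2}\|\cN_G\|_{X^k}\le CT^{1/2}$.

Equation \eqref{shock-W} is $(\del_z-A_L)\dot W=\cN_W$, where
\begin{align*}
\cN_W={}&\big[\Phi(t,\alpha,G^\sharp,W^\circ)-\del_*W^\circ\big]\\
&+\big[\Phi(t,\alpha,G,W)-\Phi(t,\alpha,G^\sharp,W^\circ)-A_L\dot W\big]+(\del_z-\del_*)\dot W+\Psi\,\delta ZW.
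\end{align*}
The last two terms are $O(T)$ by Lemma \ref{lem-calc}. Since $(t,G^\sharp,W^\circ)-(0,G^0,\bar W_L)$ is $O(T)$ in $B^k$, the second bracket is bounded in $X^k$ by
\[ C\big(\|\dot G\|_{X^k}+T\|\dot W\|_{X^k}+\|\dot W\|_{X^k}^2\big). \]
The first bracket differs from $\Phi(0,\alpha,G^0,\bar W_L)-\del_z\bar W_L$ by $O(T)$ in $X^{k-1}$. For bounded $z$ this is clear. For $\pm z\ge1$, the identity $\Phi(t,\alpha,G_\pm,W_\pm)=0$ lets us factor $\psi_L\tilde W$ out of both $\Phi$ terms, and $\del_*W^\circ-\del_z\bar W_L=\delta\del_yW_\pm$. Finally, $\Phi(0,\alpha,G^0,\bar W_L)-\del_z\bar W_L$ vanishes for $|z|\le L$, and it is $O(1/|z|)$ with its derivatives by Lemma \ref{lem-profile}. Its norm in $X^{k-1}$ is thus $O(L^{-1/4})$. This proves \eqref{key}.

\subsubsection*{Contacts}
Write $\bV=\bV^\circ+\dot\bV$ and $P=P^\sharp+\dot P$. For $w=(\dot\sigma,\dot v,\dot\eta,\dot P,q)$ let
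\begin{align*}
\|w\|_{\cX}&=\|\dot\bV\|_{X^k}+T^{-1/2}\|\dot P\|_{X^k}+T^{1/2}\|q\|_{X^{k-1}},\\
\|f\|_{\cY}&=T[f_\sigma]+\|f_v\|_{\mathrm{par}}+\|f_\eta\|_{\mathrm{par}}+T^{-1/2}\|f_P\|_{X^k}+T^{1/2}\|f_q\|_{X^{k-1}},\\
\cL w&=\big(\del_t\dot\sigma,\ (\del_t-\mu\del_z^2)\dot v,\ (\del_t-\kappa c_p^{-1}\del_z^2)\dot\eta,\ \dot P,\ q\big).
\end{align*}
Lemma \ref{lem-heat} gives (CK1) for small $T$. We define $\cN$ by \eqref{structure}, by \eqref{c-P} integrated from $P=P_\pm$ at $y=0$, and by \eqref{c-q}.

Let $\|w\|_{\cX}\le R_1$. By Lemma \ref{lem-calc}, $\delta q$ and $\delta\del q$ are $O(T)$ in $X^{k-1}$; here we use $\delta\del_t=T\eps\del_\tau$ and $\delta Z=T^2\eps Z$. Hence $h\sim_{k-1}h_\pm$. Applying \eqref{I-est} to $Y=\cI h$ and $\del Y=\cI\del h$, we obtain
\[ \bu\sim_k\bu_\pm,\qquad \|Y\|_{B^k}+\|N-n\|_{B^k}\le CT. \]
It follows that $\del_*\bu$, $\sS$ and $\sH$ are bounded in $X^{k-1}$. By the choice \eqref{sigma0}, we also have
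\begin{equation}\label{g-small}
\|\sg-1\|_{B^k}\le C(T+\|w\|_{\cX}).
\end{equation}

The right-hand side of \eqref{c-q} is bounded in $X^{k-1}$. By \eqref{euler-contact} and \eqref{I-est}, $\|\cN_P\|_{X^k}\le CT$. So these two components contribute $O(T^{1/2})$ to \eqref{key}. From the description in Section \ref{subsec-structure}, \eqref{euler-contact} and Lemma \ref{lem-calc},
\[ [E(\bu)-\del_t\bV^\circ]\le C,\qquad \|K\|_{X^{k-1}}+\|J\|_{X^{k-1}}\le C,\qquad \|J'\|_{X^{k-1}}\le CT^{1/2}. \]
In the last bound we used that $\del_*P=\del_*\dot P+\delta\del_y(P^\sharp)$, and that $\del_y(P^\sharp)$ is bounded in $B^k$ by \eqref{sharp}. The first bound already deals with $\cN_\sigma$.

For $v$, put $M=\sg\Pi+n\otimes n$. By \eqref{structure} and \eqref{fluxes}, $\cN_v=f_1+f_2+\del_zf_3$ with
\begin{align*}
f_1&=E_v-\del_tv^\circ,\\
f_2&=K_v+(\del_*-\del_z)J_v+\mu\,\del_z(M\del_*v^\circ),\\
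f_3&=\mu(M-I)\del_z\dot v+\mu M(\del_*-\del_z)\dot v+J_v'.
\end{align*}
Since $v^\circ$ is smooth, $\del_*v^\circ$ is bounded in $X^k$, so $f_2$ is bounded in $X^{k-1}$. By \eqref{g-small}, $\|f_3\|_{X^{k-1}}\le C(T^{1/2}+\|w\|_{\cX}^2)$. Therefore $\|\cN_v\|_{\mathrm{par}}\le C(T^{1/2}+\|w\|_{\cX}^2)$. The same decomposition, with $\sg$ and $\kappa/c_p$ in place of $M$ and $\mu$, applies to $\eta$. This proves \eqref{key}.

\subsection{Approximate solutions}
We write \eqref{NS}, solved for $\del_tU$, as $\cE_\nu(U)=0$. Let $\sr=\dist(x,\Sigma(t))$.

\begin{prop}\label{prop-approx}
Let $J\in\mathbb N$. There is $t_1>0$ such that for every sufficiently small $r>0$, there are $c,C>0$ with the following property. For all small $\nu$ there is a function $U^a$ on $\{0\le t\le t_1,\ \sr\le10r\}$, with values in a fixed compact subset of $\{\rho,\theta>0\}$, such that
\begin{gather}
|\nabla_{t,x}^jU^a|\le C\delta^{-j},\qquad |\nabla_{t,x}^j\cE_\nu(U^a)|\le Ce^{-c/\delta}\qquad(j\le J),\label{ap1}\\
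|U^a-U^E|\le C(1+\sr/\delta)^{-3/4},\label{ap2}\\
|\nabla_{t,x}^j(U^a-U^E)|\le C_j\,\delta^{3/4}\qquad\text{for }\sr\ge r\text{ and all }j.\label{ap3}
\end{gather}
\end{prop}

\begin{proof}
Take $k=J+4$. By \eqref{key}, we can choose first $R$ and then $T$ so small that (CK1) and (CK2) hold with $a_0=\fm$ and $m=C\fm$. From now on $T$ is fixed, and constants may depend on it. For any fixed $a_*\le1/10$, Theorem \ref{thm-CK} gives a bounded $w\in\cX_{a_*}$ whose residual is $O(e^{-c/\delta})$, with $c$ proportional to $a_*$. It is real at real points, since $\cS$ and $\cN$ preserve this property.

On the real set $\{|t|\le T/4,\ |y|\le T^2/8\}$ we have $\sd\ge1/4$. There, derivatives in $\tau$ and $\alpha$ cost only a constant, and each derivative in $y$ costs $C/\delta$. The residual of \eqref{NS} is controlled by the residuals of \eqref{shock-G}--\eqref{shock-W}, or of \eqref{c-sigma}--\eqref{c-q}, and their first derivatives. This gives \eqref{ap1} in the variables $(t,\alpha,y)$, after decreasing $c$. The weight $\varpi$ gives \eqref{ap2}. For $|y|\ge2a_*T^2$, the function $w$ is holomorphic in $y$ on discs of radius independent of $\delta$, and it is $O(\delta^{3/4})$ on them. This gives \eqref{ap3} in that region.

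At a contact we must also return from $y$ to $Y$. The derivative $h=\del_yY$ lies between positive constants, $|\nabla^jY|\le C\delta^{1-j}$ for $1\le j\le k$, and $|Y-Y^\sharp|\le C\varpi$. For $\pm y\ge2a_*T^2$, the difference $Y-Y_\pm$ is $O(\delta^{3/4})$ with all its derivatives. So the three estimates are preserved, and $|y|$ is comparable to $\sr$. Given a small $r$, we choose $a_*$ so that $\sr\ge r$ implies $|y|\ge2a_*T^2$.
\end{proof}

\section{From approximate to exact solutions}\label{sec-exact}

Away from the fronts the flow is not analytic, and near them errors may grow at the rate $1/\delta_i$. Both difficulties are handled by an energy estimate with an exponential weight that decreases in time. With $W=(u,\theta)$ as before,
\[ \cE_\nu(U)=\del_tU+\sum_ia_i(U)\del_{x_i}U-\nu\sum_{i,l}b_{il}(U)\del_{x_i}\del_{x_l}W-\nu Q(U,\nabla W), \]
where $Q$ is quadratic in $\nabla W$, and the last two terms are absent from the equation for $\rho$. The matrix $A_0=\operatorname{diag}(\theta/\rho,\rho I,c_v\rho/\theta)$ symmetrises the $a_i$. It turns the second order part into $b(\theta)(\mu\Delta u+(\mu+\lambda)\nabla\dv u)$ and $\kappa\theta^{-1}b(\theta)\Delta\theta$.

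We use the standard local theory \cite{VH,Kaw}. Smooth data with $\rho,\theta>0$ launch a unique smooth solution. It continues for as long as it is bounded in $H^s$, for some $s>d/2+3$, and $\rho,\theta$ stay bounded away from zero.

\begin{lem}[Weighted energy estimate]\label{lem-energy}
Let $s\ge2d+6$ be even, let $\nu,T_*\le1$, and let $\mathcal K\subset\{\rho,\theta>0\}$ be compact. There are $c_0,C_0,p_0>0$, depending only on $s$, $\mathcal K$ and the gas, with the following property. Let $U^a\in C^{s+3}([0,T_*]\times\TT^d;\mathcal K)$, and put
\[ \mathcal A=1+\sup_t\|U^a(t)\|_{C^{s+2}},\qquad \Lambda=1+|\nabla U^a|+\nu|\nabla^2U^a|+\nu|\nabla U^a|^2. \]
Let $\phi\ge0$ be a Lipschitz function such that, for a constant $B\ge0$,
\begin{equation}\label{weight}
\del_t\phi+C_0\big(|\nabla\phi|+\nu|\nabla\phi|^2+\Lambda\big)\le B\quad\text{a.e.}
\end{equation}
If $U$ is a smooth solution of \eqref{NS} with $U(0)=U^a(0)$, then for as long as $V=U-U^a$ satisfies $\|V\|_{C^{s/2+2}}\le c_0$,
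\begin{equation}\label{energy}
\sum_{j\le s}\|e^\phi\nabla^jV\|_{L^2}\le C(B)\,\mathcal A^{p_0}\sup_t\sum_{j\le s}\|e^\phi\nabla^j\cE_\nu(U^a)\|_{L^2}.
\end{equation}
If $U^a(0)$ is smooth and the right-hand side is small enough, then $U$ exists and satisfies \eqref{energy} on all of $[0,T_*]$.
\end{lem}

\begin{proof}
Let $V'$ be the $(u,\theta)$ part of $V$, and let $V_\beta=\del_x^\beta V$ with $|\beta|=j\le s$. Subtracting the two equations and differentiating, we find
\[ \del_tV_\beta+\sum_ia_i(U)\del_{x_i}V_\beta-\nu\sum_{i,l}b_{il}(U)\del_{x_i}\del_{x_l}V'_\beta=f_\beta, \]
where
\[ |f_\beta|\le C\Lambda|\nabla^jV|+C(\nu\Lambda)^{1/2}|\nabla^{j+1}V'|+C\mathcal A^{s+2}\sum_{i<j}|\nabla^iV|+|\nabla^j\cE_\nu(U^a)|. \]
Indeed, in each term of the Leibniz expansion, all factors of $V$ but the most differentiated one are bounded by hypothesis. The coefficient of $\nabla^{j+1}V'$ is $O(\nu(1+|\nabla U^a|))$, and that of $\nabla^jV$ is $O(\Lambda)$.

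Multiply by $e^{2\phi}A_0(U)V_\beta$, sum over $|\beta|=j$, and integrate by parts. The equation gives $|\del_tU|\le C\Lambda$. The viscous term yields the dissipation $c\nu\|e^\phi\nabla^{j+1}V'\|_{L^2}^2$, which absorbs every occurrence of $\nabla^{j+1}V'$ by Young's inequality. The remaining terms of order $j$ are controlled by \eqref{weight} if $C_0$ is large. So $e_j=\sum_{|\beta|=j}\int e^{2\phi}A_0V_\beta\cdot V_\beta$ satisfies
\[ e_j'\le C(B+1)e_j+C\mathcal A^{2s+4}\sum_{i<j}e_i+C\|e^\phi\nabla^j\cE_\nu(U^a)\|_{L^2}^2. \]
Gr\"onwall's inequality and induction on $j$ give \eqref{energy}. The last claim follows by a continuity argument, since $\phi\ge0$ and $H^s\subset C^{s/2+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Fix $s=2d+6$. Let $\sr_i=\dist(x,\Sigma_i(t))$, and let $U^i$ be given by Proposition \ref{prop-approx} for $\Sigma_i$, with $J=s+5$. We use one value of $r$, so small that the sets $\{\sr_i\le10r\}$ are disjoint tubular neighbourhoods. The time $T_*$ will be decreased finitely many times, independently of $\nu$. All cutoff functions take values in $[0,1]$.

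\emph{Step 1: a solution away from the fronts.} Modify $U^E(0)$ in the sets $\{\sr_i<2r\}$ so that it becomes smooth on $\TT^d$, and let $\tilde U$ be the smooth Euler solution with these data. By finite speed of propagation, $\tilde U=U^E$ on $\{\min_i\sr_i\ge3r\}$ for $t\le T_*$. Take $\zeta_1\in C_c^\infty(2r,10r)$ equal to $1$ on $[3r,9r]$, and put
\[ g(x)=\sum_i\zeta_1(\sr_i)(U^i-U^E)\big|_{t=0}. \]
Let $\bar\delta=\max_i\delta_i$. By \eqref{ap3}, both $g$ and $\cE_\nu(\tilde U+g)$ are $O(\bar\delta^{3/4})$ with all their derivatives. We apply Lemma \ref{lem-energy} to $\tilde U+g$, with $\phi=0$ and a large Sobolev index. This gives a smooth solution $U^o$ of \eqref{NS} on $[0,T_*]$ with
\begin{equation}\label{outer}
U^o(0)=\tilde U(0)+g,\qquad \sup_t\|U^o-\tilde U\|_{C^{s+5}}\le C\bar\delta^{3/4}.
\end{equation}

\emph{Step 2: agreement in the overlap.} Take $\zeta_2\in C_c^\infty(3r,9r)$ equal to $1$ on $[4r,8r]$. The function
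\[ U^b=U^o+\sum_i\zeta_2(\sr_i)(U^i-U^o) \]
has the same initial data as $U^o$. By \eqref{ap3} and \eqref{outer}, it is bounded in $C^{s+4}$, and $U^b-U^o\to0$ in that norm. Its residual is bounded everywhere, and is $O(e^{-c/\sqrt\nu})$ where $4r\le\sr_i\le8r$. Let $\beta=\min(1,c/4r)$ and
\[ \phi=\beta\nu^{-1/2}\sum_i\big(2r-|\sr_i-6r|-Mt\big)_+. \]
For a large constant $M$, \eqref{weight} holds with $B$ independent of $\nu$. We apply \eqref{energy}, with index $s+2$, to the solution $U^o$ and the approximation $U^b$. The right-hand side is bounded. If $MT_*\le r/2$, we conclude that
\begin{equation}\label{overlap}
\|U^i-U^o\|_{H^{s+2}(5r<\sr_i<7r)}\le Ce^{-\beta r/(2\sqrt\nu)}.
\end{equation}

\emph{Step 3: gluing.} Take a smooth $\zeta_3$ equal to $1$ on $[0,5r]$ and to $0$ on $[7r,\infty)$, and set
\[ U^a=U^o+\sum_i\zeta_3(\sr_i)(U^i-U^o),\qquad \phi=\beta\sum_i\delta_i^{-1}(2r-\sr_i-Mt)_+. \]
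For this $U^a$ we have $\mathcal A\le C\nu^{-s-2}$. By \eqref{ap1}, $\Lambda\le C/\delta_i$ on $\{\sr_i\le r\}$. By \eqref{ap3} and \eqref{outer}, $\Lambda\le C$ elsewhere. Where the $i$th term of $\phi$ is positive,
\[ \del_t\phi\le-\beta(M-C)/\delta_i,\qquad |\nabla\phi|+\nu|\nabla\phi|^2\le2/\delta_i. \]
This region contains $\{\sr_i\le r\}$ if $MT_*\le r/2$. So, after increasing $M$ and decreasing $T_*$, \eqref{weight} holds with $B$ independent of $\nu$.

Where $\sr_i\le5r$, the residual is $O(e^{-c/\delta_i})$ and $e^\phi\le e^{c/(2\delta_i)}$. Where $5r<\sr_i<7r$, we have $\phi=0$ and the residual is controlled by \eqref{overlap}. Elsewhere it vanishes. The right-hand side of \eqref{energy} is therefore $O(e^{-c'/\sqrt\nu})$ for some $c'>0$. All of these bounds persist if $U^a$ is mollified in $x$ at a small enough scale depending on $\nu$, so we may assume that $U^a(0)$ is smooth.

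For small $\nu$, Lemma \ref{lem-energy} now gives a smooth solution $U^\nu$ on $[0,T_*]$ with
\[ \sup_t\|U^\nu-U^a\|_{H^s}\le Ce^{-c'/\sqrt\nu}. \]
Together with \eqref{ap2} and \eqref{outer}, this proves \eqref{main-est}. The $L^2$ bounds follow because $\int_{\R}(1+|y|/\delta)^{-3/2}dy=4\delta$.
\end{proof}

\begin{rem}
The solutions satisfy $|\nabla U^\nu|\le C/\delta_i$ near $\Sigma_i$. If $U^E$ has a nonzero jump across $\Sigma_i(t)$, it follows that $\|U^\nu(t)-U^E(t)\|_{L^2}\ge c\,\delta_i^{1/2}$. So the rates in Theorem \ref{main-thm} are attained by these solutions.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BB} S.~Bianchini and A.~Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. \textbf{161} (2005), 223--342.

\bibitem{Caf} R.~E. Caflisch, \emph{A simplified version of the abstract Cauchy--Kowalewski theorem with weak singularities}, Bull. Amer. Math. Soc. \textbf{23} (1990), 495--500.

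\bibitem{CLS} R.~E. Caflisch, M.~C. Lombardo and M.~Sammartino, \emph{Vortex layers of small thickness}, Comm. Pure Appl. Math. \textbf{73} (2020), 2104--2179.

\bibitem{CCVW} G.~Chen, J.~Cheng, A.~F. Vasseur and Y.~Wang, \emph{Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations}, arXiv:2610.10341.

\bibitem{CS} J.-F. Coulombel and P.~Secchi, \emph{Nonlinear compressible vortex sheets in two space dimensions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 85--139.

\bibitem{EFM} A.~Enciso, A.~J. Fern\'andez and D.~Meyer, \emph{Vortex-sheet desingularization for three-dimensional ideal fluids}, arXiv:2607.19233.

\bibitem{GL} P.~R. Garabedian and H.~M. Lieberstein, \emph{On the numerical calculation of detached bow shock waves in hypersonic flow}, J. Aeronaut. Sci. \textbf{25} (1958), 109--118.

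\bibitem{Gil} D.~Gilbarg, \emph{The existence and limit behavior of the one-dimensional shock layer}, Amer. J. Math. \textbf{73} (1951), 256--274.

\bibitem{GX} J.~Goodman and Z.~Xin, \emph{Viscous limits for piecewise smooth solutions to systems of conservation laws}, Arch. Rational Mech. Anal. \textbf{121} (1992), 235--265.

\bibitem{GMWZ} O.~Gu\`es, G.~M\'etivier, M.~Williams and K.~Zumbrun, \emph{Navier--Stokes regularization of multidimensional Euler shocks}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{39} (2006), 75--175.

\bibitem{Har} E.~Harabetian, \emph{A convergent series expansion for hyperbolic systems of conservation laws}, Trans. Amer. Math. Soc. \textbf{294} (1986), 383--424.

\bibitem{HL} D.~Hoff and T.-P. Liu, \emph{The inviscid limit for the Navier--Stokes equations of compressible, isentropic flow with shock data}, Indiana Univ. Math. J. \textbf{38} (1989), 861--915.

\bibitem{HLZ} J.~Humpherys, G.~Lyng and K.~Zumbrun, \emph{Multidimensional stability of large-amplitude Navier--Stokes shocks}, Arch. Ration. Mech. Anal. \textbf{226} (2017), 923--973.

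\bibitem{KV} M.-J. Kang and A.~F. Vasseur, \emph{Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems}, Invent. Math. \textbf{224} (2021), 55--146.

\bibitem{Kaw} S.~Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, thesis, Kyoto University, 1983.

\bibitem{KR} C.~Khor and J.~L. Rodrigo, \emph{Local existence of analytic sharp fronts for singular SQG}, Nonlinear Anal. \textbf{202} (2021), 112116.

\bibitem{Leb} G.~Lebeau, \emph{Non linear optic and supercritical wave equation}, Bull. Soc. Roy. Sci. Li\`ege \textbf{70} (2001), 267--306.

\bibitem{Lu} H.~Lu, \emph{Vanishing viscosity limit to vortex sheet for the isentropic compressible circularly symmetric 2D flow}, arXiv:1906.10599.

\bibitem{Ma} S.~Ma, \emph{Zero dissipation limit to strong contact discontinuity for the 1-D compressible Navier--Stokes equations}, J. Differential Equations \textbf{248} (2010), 95--110.

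\bibitem{Nei} A.~I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.

\bibitem{Rou} F.~Rousset, \emph{Viscous approximation of strong shocks of systems of conservation laws}, SIAM J. Math. Anal. \textbf{35} (2003), 492--519.

\bibitem{SC} M.~Sammartino and R.~E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II}, Comm. Math. Phys. \textbf{192} (1998), 433--461 and 463--491.

\bibitem{VH} A.~I. Vol'pert and S.~I. Hudjaev, \emph{On the Cauchy problem for composite systems of nonlinear differential equations}, Math. USSR-Sb. \textbf{16} (1972), 517--544.

\bibitem{WWZ} C.~Wang, Y.~Wang and Z.~Zhang, \emph{Zero-viscosity limit of the compressible Navier--Stokes equations in the analytic setting}, arXiv preprint, 2023.

\bibitem{Wang} Yujie Wang, \emph{Vanishing dissipation limit to planar Euler shock for the full compressible Navier--Stokes equations in $\R^3$}, arXiv:2611.21130.

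\end{thebibliography}

\end{document}
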